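\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}

\title{Classical Simulation of Noiseless Boson Sampling with Threshold Detectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that boson sampling with threshold detectors is classically easy on average once
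collisions are frequent, even without loss or noise. That is, let $n$ photons pass through a
Haar random interferometer on $m$ modes. We sample the click pattern with mean total variation
error $\eps$ in time polynomial in $m$ and $1/\eps$ whenever $\eps\ge m^Ce^{-cn^2/m}$. This
covers every $\eps$ for a linear number of modes, and inverse polynomial $\eps$ up to
$m\asymp n^2/\log n$, where collision-free outcomes stop being negligible. The result also holds
for Gaussian boson sampling with equally squeezed inputs. Our method splits a click probability
into parts of low, intermediate and high degree. The first can be computed exactly, the second is
small for most interferometers, and the third is erased by the detectors. For single photons and
a linear number of modes, we also treat parity detectors and all other detectors which confuse
two photon numbers.
\end{abstract}

\tableofcontents

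\section{Introduction}

Let $U$ be a Haar random $m\times m$ unitary matrix, viewed as an interferometer, and let
$\Omega=\{a\in\mathbb Z_{\ge0}^m:|a|=n\}$, where $|a|=\sum_ia_i$. If one photon enters each of the
first $n$ modes, then the output configuration $a\in\Omega$ has probability
\[
p_U(a)=\frac{|\operatorname{Per}U_a|^2}{a_1!\cdots a_m!},
\]
where $U_a$ consists of the first $n$ columns of $U$ with row $i$ repeated $a_i$ times. A
\emph{threshold detector} reports only whether $a_i>0$. We are interested in the cost of sampling
from the \emph{click distribution}
\[
P_U(S)=\sum_{a:\ \supp a=S}p_U(a),\qquad S\subseteq[m],
\]
and from its analogue for squeezed light.

Aaronson and Arkhipov \cite{AA} gave evidence that $p_U$ is hard to sample approximately when
$m\gg n^2$. In that regime two photons rarely share a mode, so the type of detector does not
matter. Quesada, Arrazola and Killoran \cite{QAK} used the same observation to carry the hardness
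argument for Gaussian boson sampling over to threshold detectors. Experiments, however, have
$m=\Theta(n)$. For this regime Bouland et al.\ \cite{Bou} gave hardness evidence assuming
detectors which count photons, whereas the Jiuzhang experiment \cite{Zho} used threshold detectors
and the atomic sampler of \cite{You} measured parities. Threshold and parity detection with a
linear number of modes were recently studied by Go, Jeong and Oh \cite{GJO}.

On the algorithmic side, collisions were known to speed up simulations which still take
exponential time \cite{Bul}. The polynomial time algorithms of Go and Jeong \cite{GJ}, Lim
\cite{Lim}, and Angrisani and Mhiri \cite{AM} require that a fixed fraction of the photons is
lost. Like the earlier work of Kalai and Kindler \cite{KK}, they use noise to damp correlations of
high degree. As far as we know, it was open whether the noiseless click distribution can be sampled
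efficiently when $m=\Theta(n)$. We show that it can.

\subsection{Main result}

Fix $K\ge1$ and let $m\ge2$. We consider two input states $\rho$ with $n$ photons.
\begin{enumerate}
\item[(F)] One photon in each of the first $n\le m$ modes.
\item[(G)] The normalized $n$-photon component of $m$ equally squeezed vacuum states, where $n$ is
even and $n\le Km$.
\end{enumerate}
Throughout, $c$ and $C$ are positive constants which depend only on $K$ and may change from line to
line. Running times count arithmetic operations.

\begin{theorem}\label{thm:main}
There are constants $c,C$ such that for both inputs and every $\eps\in(0,1)$ with
\begin{equation}\label{eq:range}
\eps\ge m^Ce^{-cn^2/m},
\end{equation}
the following hold.
\begin{enumerate}
\item Given $U$ and $S$, a deterministic algorithm computes in time $(m/\eps)^C$ a number
$\widetilde P_U(S)$ such that $\E_U\sum_S|\widetilde P_U(S)-P_U(S)|\le\eps$.
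\item Given $U$, a classical randomized algorithm samples in time $(m/\eps)^C$ from a distribution
$P'_U$ such that $\E_U\TV(P'_U,P_U)\le\eps$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The click distribution can be sampled classically with mean error $\eps$ in time polynomial in $m$
and $1/\eps$ in each of the following cases.
\begin{enumerate}
\item Single photons, $n\le m\le Kn$, and any $\eps$.
\item Single photons, $n\le m\le n^2/(C_A\log n)$, and $\eps=n^{-A}$, for any fixed $A>0$.
\item Gaussian boson sampling with the same fixed squeezing in all $m$ modes, and any $\eps$.
\end{enumerate}
\end{corollary}

For a linear number of modes, the particular form of the detector is unimportant.

\begin{theorem}\label{thm:other}
Consider the input \textup{(F)} with $n\le m\le Kn$. Suppose that detector $i$ reports
$\varphi(a_i)$, where $\varphi$ is any function with $\varphi(u)=\varphi(v)$ for some $u<v$. Let
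$\Lambda=m\bigl(\frac n{m+n}\bigr)^v$. There are constants $c,C$ such that the readout can be
sampled classically with mean error $\eps$ in time $(n/\eps)^C$ whenever
\[
1>\eps\ge\max\bigl(e^{-n^{1/4}},\ n^Ce^{-c\Lambda}\bigr).
\]
\end{theorem}

These results are averages over $U$, and we have not tried to make the exponents practical. They do
not cover structured interferometers, unequal squeezing, or squeezed light with empty input modes.

\subsection{Examples and consequences}

\subsubsection{The range of parameters}
For $m\ge2n$, the mean probability of a collision-free outcome is
$\binom mn/\binom{m+n-1}n\ge e^{-2n^2/m}$, and on these outcomes the click pattern determines $a$.
A sampler whose error is much smaller than $e^{-2n^2/m}$ therefore reproduces the collision-free
part of ordinary boson sampling. Hence \eqref{eq:range} cannot be improved, apart from the constant
$c$ and the polynomial factor, without also simulating that problem.

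\subsubsection{Average-case hardness}
Let $\pi(S)=\E_UP_U(S)$ and draw $S$ from $\pi$. By Markov's inequality, Theorem \ref{thm:main}
estimates $P_U(S)$ to within $\sqrt\eps\,\pi(S)$ with probability at least $1-\sqrt\eps$. This is
the accuracy required by the usual hardness argument for sampling. Thus the analogue for threshold
detectors of \cite[Conjecture 1]{Bou} is false for $m=\Theta(n)$, unless $\#\mathsf P$ functions can
be computed in randomized polynomial time. There is no conflict with hardness at exponentially small
error.

\subsubsection{Parity and limited resolution}
Parity detectors satisfy Theorem \ref{thm:other} with $(u,v)=(0,2)$. Detectors which count up to
$b$ photons satisfy it with $(u,v)=(b,b+1)$, and $\Lambda\ge\sqrt n$ as long as $b+1\le c\log n$.
So with a linear number of modes, hardness at inverse polynomial error requires a resolution which
grows logarithmically with $n$.

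\subsection{Operators and their degrees}

We now collect the standard facts used in the proofs. Write $[x]_d$ and $(x)_d$ for the falling and
rising factorials. Let $\cH_n^\ell=\operatorname{Sym}^n\CC^\ell$, where $\ell\ge2$. It has dimension
$D(\ell,n)=\binom{\ell+n-1}n$ and orthonormal basis $|a\rangle=z^a/\sqrt{a!}$. A linear map $A$
induces $\Gamma(A)=\Gamma_n(A)=\operatorname{Sym}^nA$. The norm of an operator is always the
Hilbert--Schmidt norm.

Under conjugation by $\mathrm U(\ell)$, the operators on $\cH_n^\ell$ split into inequivalent
irreducible spaces $\cV_0,\dots,\cV_n$, where $\cV_d$ has highest weight $(d,0,\dots,0,-d)$; see
\cite{Mhi}. We write $X_d$ for the component of $X$ in $\cV_d$, and call $d$ its \emph{degree}.
Components of diagonal operators are diagonal. The diagonal operators in $\cV_d$ form a space of
dimension $N(\ell,d)$, where
\[
N(\ell,d)=\frac{\ell-1}{\ell+d-1}D(\ell,d),\qquad
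\dim\cV_d=\frac{\ell+2d-1}{\ell-1}N(\ell,d)^2 .
\]

\subsubsection{Husimi functions}
For $u$ on the unit sphere, let $Q_X(u)=\langle u^{\otimes n},Xu^{\otimes n}\rangle$. This map sends
$\cV_d$ onto the spherical harmonics of bidegree $(d,d)$. For a real harmonic $Q$ of this kind, the
addition formula \cite{Fol} gives
\begin{equation}\label{eq:zonal}
\begin{gathered}
\int_{\mathrm U(\ell)}Q(Wu)Q(Wv)\,dW=\|Q\|_{L^2}^2\,Z_d(|\langle u,v\rangle|^2),\\
Z_d(x)=\frac1{N(\ell,d)}\sum_{j=0}^d(-1)^{d-j}\binom dj\binom{d+\ell-2+j}jx^j .
\end{gathered}
\end{equation}
If $x\sim\mathrm{Beta}(1,b)$ and $p_k(x)=P_k^{(b-1,0)}(2x-1)$ is the Jacobi polynomial, then
Rodrigues' formula gives
\begin{equation}\label{eq:jacobi}
\frac{\E\,x^hp_k(x)}{\E\,x^h}=\binom hk\frac{(b)_k}{(h+b+1)_k},\qquad
\E\,p_k(x)^2=\frac b{2k+b},\qquad p_k(1)=\frac{(b)_k}{k!}.
\end{equation}
For $b=\ell-1$ we have $Z_d=p_d/p_d(1)$. The map $X\mapsto Q_X$ composed with its adjoint has kernel
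$|\langle u,v\rangle|^{2n}$, with eigenvalues $\E\,x^nZ_d(x)$. Therefore
\begin{equation}\label{eq:berezin}
\|Q_{X_d}\|_{L^2}^2=\frac{[n]_d}{(n+\ell)_d}\cdot\frac{\|X_d\|^2}{D(\ell,n)} .
\end{equation}

\subsubsection{Partial traces}
Let $\gamma_d$ trace out all but $d$ photons, so that
\begin{equation}\label{eq:gamma}
\gamma_d(\proj a)=\binom nd^{-1}\sum_{|t|=d}\prod_i\binom{a_i}{t_i}\proj t .
\end{equation}
The adjoint of $\gamma_d$ preserves Husimi functions. Applying \eqref{eq:berezin} with $n$ photons
and with $d$ photons gives
\begin{equation}\label{eq:trace}
D(\ell,n)\|X_d\|^2=D(\ell,d)\binom nd\frac{(\ell+d)_d}{(\ell+n)_d}\|(\gamma_dX)_d\|^2 .
\end{equation}

\begin{definition}
The \emph{weight} of $X$ in degree $d$ is $\beta_d(X)=D(\ell,n)\|X_d\|^2/\sqrt{\dim\cV_d}$.
\end{definition}
By \eqref{eq:trace},
\begin{equation}\label{eq:beta}
\beta_d(X)\le\frac{\ell+d-1}{\ell-1}\cdot\frac{(\ell+d)_d}{(\ell+n)_d}\binom nd\|(\gamma_dX)_d\|^2 .
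\end{equation}

\subsubsection{Two copies}
By Pieri's rule, $\cH_n^\ell\otimes\cH_n^\ell$ contains each irreducible representation
$(n+J,n-J)$, $0\le J\le n$, exactly once. Let $\Pi_J$ be the corresponding projections. For
Hermitian $X$ we define $f_X$ by
\begin{equation}\label{eq:profile}
\int_{\mathrm U(\ell)}\bigl(\Gamma(W)X\Gamma(W)^*\bigr)^{\otimes2}dW
=D(\ell,n)^{-2}\sum_Jf_X(J)\Pi_J .
\end{equation}
Schur orthogonality gives $f_X=\sum_df_{X_d}$, and $f_{X_0}=1$ if $\Tr X=1$.

Let $M_j$ be the operator which exchanges $j$ photons between the two copies, compressed to
$\cH_n^\ell\otimes\cH_n^\ell$. By Schur--Weyl duality, its eigenvalues are the normalized
eigenvalues of the Johnson scheme on $n$-subsets of a $2n$-set \cite{Del}. That is, it acts on the
range of $\Pi_J$ by
\begin{equation}\label{eq:johnson}
M_j(J)=\binom nj^{-2}\sum_i(-1)^i\binom{n-J}i\binom J{j-i}^2 .
\end{equation}

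\section{Decomposition of a Click Probability by Degree}

We may assume that $n$ is large, since otherwise the hypotheses of Theorems \ref{thm:main} and
\ref{thm:other} are empty for large $C$. We use two notions of degree. The first comes from the
group $\mathrm U(m)$ and makes sense for any detector.

\begin{definition}
Suppose that the detectors partition $\Omega$ into classes $\sigma$. Let
$B_\sigma=\sum_{a\in\sigma}\proj a$ and $\pi(\sigma)=|\sigma|/|\Omega|$. We define
\[
F_\sigma=\frac{\Tr(B_\sigma\Gamma(U)\rho\,\Gamma(U)^*)}{\pi(\sigma)},\qquad
F_\sigma^{(d)}=\frac{\Tr(B_\sigma\Gamma(U)\rho_d\Gamma(U)^*)}{\pi(\sigma)} .
\]
\end{definition}
The readout $\sigma$ has probability $\pi(\sigma)F_\sigma$, and $\E_UF_\sigma=1$. The functions
$F_\sigma^{(d)}$ are orthogonal in $L^2(\mathrm U(m))$ and sum to $F_\sigma$. For threshold detectors
the classes are the sets $S$.

The second notion of degree comes from the unitary group of the modes which click.

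\begin{definition}
We say that $S$ is \emph{typical} if $s=|S|$ satisfies $nm/(m+2n)\le s\le n$. In particular,
$s\ge n/(1+2K)$.

Let $\tau$ be $B_S/\Tr B_S$, regarded as an operator on $\cH_n^s$. In case (F), let $\tau'$ be $\rho$
regarded as an operator on $\cH_n^n$, and let $A=U_{S,[n]}$. In case (G), let $A=U_{S,[m]}$. We put
\[
\Phi(X,Y)=D(m,n)\Tr\bigl(X\Gamma(A)Y\Gamma(A)^*\bigr).
\]
Writing $X_{\le r}=X_0+\dots+X_r$, the \emph{truncation of order $r$} is
\[
\Phi_r=\Phi(\tau_{\le r},\tau'_{\le r})\ \text{ in case (F)},\qquad
\Phi_r=\Phi(\tau_{\le r},\rho)\ \text{ in case (G)}.
\]
\end{definition}
Note that $\Phi_n=F_S$, and that $\tau'$ is the special case $s=n$ of $\tau$.

\begin{example}
In case (F), $\Phi_0=h_n/\E h_n$, where $h_n$ is the complete homogeneous symmetric polynomial in the
eigenvalues of $AA^*$. So the leading term depends only on the singular values of $A$.
\end{example}

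\subsection{Sketch of the proof}

We choose $d_0$ to be a small multiple of $n$ and write
\[
F_S=\Phi_r+(\Phi_{d_0}-\Phi_r)+(F_S-\Phi_{d_0}).
\]
The three terms are handled as follows.
\begin{enumerate}
\item The low part $\Phi_r$ is a combination of coefficients of determinants, and can be computed
exactly.
\item The high part is small because the degree $d$ component of $B_S$ is determined by the click
patterns of $d$ photons. When $d^2\gg m$, these are far fewer than the configurations of $d$
photons.
\item When $m$ is close to $n^2$, a direct second moment bound is too weak for the intermediate
part. We take the second moment over rotations of $A$ only, and then use log-concavity and a
fractional moment.
\end{enumerate}
Degree expansions, purity bounds such as \eqref{eq:beta}, and the clipped rejection sampling of
Section \ref{sec:sampling} are used for lossy devices in \cite{Lim,AM}. The decomposition of several
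copies into irreducible representations was applied to Gaussian permanents by Nezami \cite{Nez}.
Averaging over rotations with the spectrum held fixed is familiar from the comparison of Ising and
spherical spin glasses \cite{Com,DH}.

\section{The Error of the Truncation}

\subsection{Statement and proof from the lemmas}

\begin{theorem}\label{thm:trunc}
There are constants $C_0\ge1$ and $0<c_0\le1/(eC_0)$ with the following property. Let
$1\le r\le c_0n$. Put $\widetilde F_S=\Phi_r$ for typical $S$ and $\widetilde F_S=0$ otherwise. Then
\[
\sum_S\pi(S)\,\E_U|F_S-\widetilde F_S|\le m^C\Bigl(e^{-cn^2/m}+(C_0r/n)^{r/12}\Bigr).
\]
\end{theorem}

\begin{proof}
We use Lemmas \ref{lem:high}, \ref{lem:local}, \ref{lem:profile} and \ref{lem:tail}, which are proved
below.

\emph{Atypical sets.} There are $\binom ms\binom{n-1}{n-s}$ configurations with $s$ clicks. So under
$\pi$, the number $n-s$ is hypergeometric with mean at most $n^2/(m+n)$. If $S$ is atypical, then
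$n-s$ exceeds this bound by a factor of at least $1+m/(m+2n)$. By the Chernoff bound for sampling
without replacement \cite{Hoe}, the atypical sets contribute at most $e^{-cn^2/m}$.

\emph{Intermediate degrees.} Let $S$ be typical, let $1\le d\le n/(2+4K)$, and let $\kappa$ be the
constant in Lemma \ref{lem:tail}. Lemmas \ref{lem:local} and \ref{lem:profile} give
\[
|f_{\tau_d}(J)|\le\Bigl(C\sqrt{d/n}\,\bigl(1+\tfrac{J^2}{nd}\bigr)\Bigr)^d .
\]
With $w=J^3/(n^2d)$, we have
\[
\sqrt{d/n}\,\bigl(1+\tfrac{J^2}{nd}\bigr)\le(d/n)^{1/6}(1+w^{2/3})\le C(d/n)^{1/6}e^{\kappa w}.
\]
Hence, for some $C_0\ge1$,
\begin{equation}\label{eq:fd}
|f_{\tau_d}(J)|\le(C_0d/n)^{d/6}e^{\kappa J^3/n^2},
\end{equation}
and the same holds for $\tau'$. Let $c_0=\min\bigl(1/(eC_0),1/(2+4K)\bigr)$ and
$d_0=\lfloor c_0n\rfloor$. The factor $(C_0d/n)^{d/6}$ is at most $1$ and decreasing for $d\le d_0$.
In case (F),
\[
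\Phi_{d_0}-\Phi_r=\Phi(\tau_{\le d_0}-\tau_{\le r},\tau'_{\le d_0})
+\Phi(\tau_{\le r},\tau'_{\le d_0}-\tau'_{\le r}),
\]
and in case (G) there is only the term $\Phi(\tau_{\le d_0}-\tau_{\le r},\rho)$. For each of these
terms $\Phi(X,Y)$, summing \eqref{eq:fd} over $d$ gives
\[
|f_X(J)f_Y(J)|^{1/2}\le(n+1)(C_0r/n)^{r/12}e^{\kappa J^3/n^2},
\]
with the convention $f_Y=1$ in case (G). Lemma \ref{lem:tail} now shows that
$\E_U|\Phi_{d_0}-\Phi_r|\le n^C(C_0r/n)^{r/12}$.

\emph{High degrees.} By Lemma \ref{lem:high} and the Cauchy--Schwarz inequality, the sum of
$\pi(S)\E_U|F_S-\Phi_{d_0}|$ over typical $S$ is at most $m^Ce^{-cn^2/m}$.
\end{proof}

\subsection{High degrees}

We first bound the weights of the input states with respect to $\mathrm U(m)$.

\begin{lemma}\label{lem:input}
In case \textup{(F)}, $\beta_d(\rho)\le3\exp\bigl(-\frac{d(n-d)}{m+2n}\bigr)$. In case \textup{(G)},
$\beta_d(\rho)\le Cn$.
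\end{lemma}

\begin{proof}
In case (F), $\|\gamma_d\rho\|^2=\binom nd^{-1}$ by \eqref{eq:gamma}. Each of the $d$ factors of
$(m+d)_d/(m+n)_d$ is at most $1-(n-d)/(m+2n)$, so the bound follows from \eqref{eq:beta}.

In case (G), $\rho$ projects onto $(z_1^2+\dots+z_m^2)^h$, where $h=n/2$. Thus
$D(m,n)Q_\rho=x^h/\E x^h$, where $x=|u_1^2+\dots+u_m^2|^2$. The moments of $x$ are
\[
\E x^j=\frac{4^jj!\,(m/2)_j}{(m)_{2j}}=\frac{j!}{(b+1)_j},\qquad b=\frac{m-1}2,
\]
so $x\sim\mathrm{Beta}(1,b)$. The $\mathrm O(m)$-average of a polynomial of bidegree $(d,d)$ is, on the
sphere, a polynomial in $x$ of degree at most $d/2$. Hence $p_k(x)$ is a harmonic of bidegree
$(2k,2k)$, and $\rho_d=0$ for odd $d$. For $d=2k$, equations \eqref{eq:jacobi} and
\eqref{eq:berezin} give
\[
D(m,n)\|\rho_d\|^2=\frac{2k+b}b\left(\frac{(b)_k}{k!}\right)^2
\frac{[h]_k^2}{[n]_d}\cdot\frac{(n+m)_d}{(h+b+1)_k^2}.
\]
Here $[n]_d=4^k[h]_k[h-\frac12]_k$ and $(n+m)_d\le4^k(h+b+1)_k^2$. So the last two fractions have
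product at most $[h]_k/[h-\frac12]_k\le4^h/\binom{2h}h\le n+1$. Finally,
\[
\sqrt{\dim\cV_d}\ge N(m,d)=\frac{(b)_k(b+\frac12)_k}{k!\,(\frac12)_k}\ge\left(\frac{(b)_k}{k!}\right)^2 .
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bessel}
For any partition of $\Omega$, let $R_d$ be the dimension of the span of the operators
$(B_\sigma)_d$. Then $R_d\le N(m,d)$ and
\[
\sum_\sigma\pi(\sigma)\,\E_U\bigl(F_\sigma^{(d)}\bigr)^2\le\beta_d(\rho)\frac{R_d}{N(m,d)} .
\]
In particular, $\sum_\sigma\pi(\sigma)\E_UF_\sigma^2\le Cn^2$.
\end{lemma}

\begin{proof}
The operators $(B_\sigma)_d$ are diagonal, so $R_d\le N(m,d)$. By Schur orthogonality, the left side
equals
\[
\frac{\beta_d(\rho)}{\sqrt{\dim\cV_d}}\sum_\sigma\frac{\|(B_\sigma)_d\|^2}{\|B_\sigma\|^2}.
\]
The operators $B_\sigma/\|B_\sigma\|$ are orthonormal, and $(B_\sigma)_d$ is the projection of
$B_\sigma$ onto a fixed space of dimension $R_d$. So the sum is at most $R_d$ by Bessel's inequality.
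The last claim follows from Lemma \ref{lem:input}.
\end{proof}

We also need the following estimate, which holds because $d$ is the mode of a binomial distribution:
\begin{equation}\label{eq:mode}
D(m,d)\,x^d(1-x)^m\ge\frac m{(m+d+1)^2}\qquad\text{for }x=\frac d{m+d}.
\end{equation}

\begin{lemma}\label{lem:clicks}
For threshold detectors and $1\le d\le n$, we have $R_d/N(m,d)\le Cm\,e^{-cd^2/m}$.
\end{lemma}

\begin{proof}
Let $|t|=d$, and let $t$ have $o$ nonzero entries. By \eqref{eq:gamma}, the entry of
$\binom nd\gamma_dB_S$ at $t$ is zero unless $\supp t\subseteq S$, in which case it is
\[
[\xi^n]\prod_{i\in S}\sum_{a\ge1}\binom a{t_i}\xi^a=[\xi^n]\frac{\xi^{d+s-o}}{(1-\xi)^{d+s}} .
\]
This depends on $t$ only through $\supp t$. So the operators $\gamma_dB_S$ lie in a space of dimension
at most $\sum_{o\le d}\binom mo$. By \eqref{eq:trace}, the map $\gamma_d$ is injective on $\cV_d$, and
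so $R_d$ obeys the same bound. With $x=d/(m+d)$, we have $\sum_{o\le d}\binom mo\le x^{-d}(1+x)^m$.
Together with \eqref{eq:mode} and $d\le Km$, this gives $R_d/N(m,d)\le Cm(1-x^2)^m$.
\end{proof}

\begin{example}
Let $S=\{1,2\}$, $n=5$ and $d=4$. The configuration $t=(3,1)$ arises from $a=(3,2)$ in $2$ ways and
from $a=(4,1)$ in $4$ ways. The configuration $t=(2,2)$ arises from each of $(2,3)$ and $(3,2)$ in $3$
ways. Both totals are $6$, as the supports agree.
\end{example}

\begin{lemma}\label{lem:high}
Let $d_0=\lfloor c_0n\rfloor$ for a constant $c_0>0$. Then
\[
\sum_{S\ \mathrm{typical}}\pi(S)\,\E_U(F_S-\Phi_{d_0})^2\le m^Ce^{-cn^2/m}.
\]
\end{lemma}

\begin{proof}
Consider case (F). Let $\mathrm U(s)\times\mathrm U(n)$ act on functions of $U$ by rotating the rows in
$S$ and the first $n$ columns. Then $\Phi(\tau_k,\tau'_{k'})$ lies in the isotypic component of type
$\cV_k\otimes\cV_{k'}$. The difference $\Delta=F_S-\Phi_{d_0}$ is the sum of these terms with
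$\max(k,k')>d_0$, so it is orthogonal to $\Phi_{d_0}$.

The function $F_S^{(d)}$ is a matrix coefficient of a representation of $\mathrm U(m)$ whose weights
have all entries in $[-d,d]$. It therefore has no component with $\max(k,k')>d$, and is orthogonal to
$\Delta$ for $d\le d_0$. Hence
\[
\E\Delta^2=\E\,\Delta F_S=\E\,\Delta\sum_{d>d_0}F_S^{(d)},
\qquad\text{so}\qquad
\E\Delta^2\le\sum_{d>d_0}\E\bigl(F_S^{(d)}\bigr)^2 .
\]
Case (G) is the same, using only the rotations of the rows. Now apply Lemmas \ref{lem:input},
\ref{lem:bessel} and \ref{lem:clicks}.
\end{proof}

\subsection{Intermediate degrees}

In this subsection $S$ is typical. We first show that $\tau$ has little weight in small degrees.

\begin{lemma}\label{lem:local}
For $1\le d\le s$, we have $\beta_d(\tau)\le(Cd/n)^{d/2}$. The same holds for $\tau'$.
\end{lemma}

\begin{proof}
Put $x_i=|u_i|^2$. A diagonal operator on $\cH_d^s$ with entries $Y(t)$ has Husimi function
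$d!\sum_tY(t)x^t/t!$. Adding a multiple of $x_1+\dots+x_s$ to this homogeneous polynomial does not
change the component of degree $d$.

Let $\mu=1/(1-\xi)$. By \eqref{eq:gamma}, the polynomial $\sum_tY(t)x^t/t!$ for
$Y=\binom nd\binom{n-1}{s-1}\gamma_d\tau$ is the part of degree $d$ in $x$ of
\[
[\xi^n]\prod_{i=1}^s\bigl(\mu e^{(\mu-1)x_i}-1\bigr).
\]
We may multiply the product by $e^{-\mu(x_1+\dots+x_s)}$. Each factor then becomes
\[
\mu e^{-x_i}-e^{-\mu x_i}
=\xi\mu\Bigl(1-\sum_{j\ge2}(\mu+\dots+\mu^{j-1})\frac{(-x_i)^j}{j!}\Bigr),
\]
which has no linear term. So $Y$ has the same component of degree $d$ as a diagonal operator $Y'$
which vanishes whenever some $t_i=1$. Every other entry of $Y'$ is, up to sign, a sum of at most $2^d$
terms of the form
\[
[\xi^{n-s}]\mu^{s+j}=\binom{n+j-1}{n-s}\le\binom{n-1}{s-1}\Bigl(\frac ns\Bigr)^j,\qquad j\le d .
\]
A configuration $t$ with no entry equal to $1$ has at most $d/2$ nonzero entries, so there are at most
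$2^d(2es/d)^{d/2}$ of them. By \eqref{eq:beta},
\[
\beta_d(\tau)\le3\binom nd^{-1}\Bigl(\frac{2n}s\Bigr)^{2d}2^d\Bigl(\frac{2es}d\Bigr)^{d/2}.
\]
The claim follows from $\binom nd\ge(n/d)^d$ and $n/s\le1+2K$.
\end{proof}

\begin{lemma}\label{lem:profile}
Let $X\in\cV_d$ be a Hermitian operator on $\cH_n^\ell$, where $2\le\ell\le n$ and $1\le d\le n/2$. Then
\[
|f_X(J)|\le\beta_d(X)\Bigl(50\bigl(1+\tfrac{J^2}{nd}\bigr)\Bigr)^d .
\]
\end{lemma}

\begin{proof}
An operator on $\cH_n^\ell\otimes\cH_n^\ell$ is determined by its expectations in the vectors
$u^{\otimes n}\otimes v^{\otimes n}$. For $M_j$ this expectation is $|\langle u,v\rangle|^{2j}$. So by
\eqref{eq:zonal}, the operator \eqref{eq:profile} is obtained from $\|Q_X\|_{L^2}^2Z_d(x)$ by replacing
$x^j$ with $M_j$. By \eqref{eq:berezin},
\[
D(\ell,n)^2\|Q_X\|_{L^2}^2\le\beta_d(X)\sqrt{\dim\cV_d}\le2^d\beta_d(X)N(\ell,d).
\]
Since $d+\ell-2+j\le2n$, it follows that
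\[
|f_X(J)|\le2^d\beta_d(X)\sum_{j=0}^d\binom dj\frac{(2n)^j}{j!}|M_j(J)| .
\]
Using $1/l!\le e^d/d^l$, the sum in \eqref{eq:johnson} has absolute value at most
\[
\sum_{i+l=j}\frac{n^iJ^{2l}}{i!\,l!^2}\le e^d\frac{(n+J^2/d)^j}{j!}.
\]
Also $\binom nj\ge(n/2)^j/j!$. Thus $\frac{(2n)^j}{j!}|M_j(J)|\le e^d\bigl(8(1+\frac{J^2}{nd})\bigr)^j$.
We sum over $j$ and use $18e<50$.
\end{proof}

The last lemma shows that large values of $J$ contribute little to the first absolute moment.

\begin{lemma}\label{lem:tail}
There is a constant $\kappa>0$ such that for all Hermitian $X$ and $Y$ in case \textup{(F)},
\[
\E_U|\Phi(X,Y)|\le n^C\sum_{J=0}^n|f_X(J)f_Y(J)|^{1/2}e^{-\kappa J^3/n^2}.
\]
The same holds in case \textup{(G)} for $Y=\rho$, with $f_Y$ replaced by $1$.
\end{lemma}

\begin{proof}
We first construct random variables $w_J\ge0$, a random positive log-concave sequence $(y_j)$, and a
function $G$ such that
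\begin{gather}
\E_U|\Phi(X,Y)|\le e^{-G(n)}\sum_J|f_X(J)f_Y(J)|^{1/2}\,\E w_J^{1/2},\label{eq:cond}\\
w_J\le n^Cy_{n+J}y_{n-J},\qquad
\E y_j\le n^Ce^{G(j)}\quad(j\le2n,\ j\equiv n\bmod2).\label{eq:wy}
\end{gather}
We use the fact that the complete homogeneous polynomials $h_j$ of nonnegative numbers form a
log-concave sequence, since $h_j^2-h_{j+1}h_{j-1}$ is a Schur polynomial.

\emph{Case \textup{(F)}.} The law of $A$ is invariant under $A\mapsto WAW'$ for unitary $W,W'$. Let
$y_j=h_j$ be evaluated at the eigenvalues of $AA^*$. Then
\[
\E y_j=\E\Tr\Gamma_j(AA^*)=\frac{D(s,j)D(n,j)}{D(m,j)}=\frac{(s)_j(n)_j}{j!\,(m)_j}=:e^{G(j)} .
\]
By \eqref{eq:profile}, the average of $\Phi(X,Y)^2$ over $W$ and $W'$ is
$e^{-2G(n)}\sum_Jf_X(J)f_Y(J)w_J$. Here $w_J$ is the Schur polynomial of shape $(n+J,n-J)$ in these
eigenvalues, and $w_J\le h_{n+J}h_{n-J}$ by the Jacobi--Trudi identity. Taking square roots gives
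\eqref{eq:cond}.

\emph{Case \textup{(G)}.} Let $q(z)=\frac12z^TAA^Tz$. For even $j$ put $\psi_j=q^{j/2}/(j/2)!$ and
$g_j=\|\psi_j\|^2$, and let both vanish for odd $j$. The vector $\psi_j$ is the image under
$\Gamma_j(A)$ of a fixed vector of squared norm $(m/2)_{j/2}/(j/2)!$. Hence, for even $j$,
\[
\E g_j=\frac{(s)_j\,(m/2)_{j/2}}{(m)_j\,(j/2)!}=:e^{G(j)} .
\]
Averaging over $A\mapsto WA$ gives \eqref{eq:cond} with $w_J=\|\Pi_J(\psi_n\otimes\psi_n)\|^2$. Put
$B=AA^T$. The Takagi factorization of $B$ gives
\begin{equation}\label{eq:takagi}
\sum_jg_j\,\xi^{j/2}=\det(I-\xi BB^*)^{-1/2}.
\end{equation}
So if $h_j$ is evaluated at the eigenvalues of $BB^*$, then $h_j=\sum_{i+i'=2j}g_ig_{i'}\ge g_j^2$. We take
$y_j=\sqrt{h_j}$.

For even $j$, the polynomial $\Theta=(q(z)+q(z'))^j/j!$ has squared norm $h_j$. Let $\mathrm{SU}(2)$ act
by mixing $z$ and $z'$. The part of $\Theta$ of weight $M$ is $\psi_{j+M}\otimes\psi_{j-M}$. On the space
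of weight zero, projection onto spin $J$ is the projection $\Pi_J$ for $j$ photons, by
$(\mathrm{GL}_s,\mathrm{GL}_2)$ duality \cite{How}.

Now $\Theta$ is invariant under $\mathrm{SO}(2)$. Realize spin $J$ on binary forms in $\zeta_1,\zeta_2$ of
degree $2J$. The invariant vectors are then the multiples of $(\zeta_1^2+\zeta_2^2)^J$. This vector has a
fraction
\[
4^{-J}\binom{2i}i\binom{2J-2i}{J-i}\ge\frac1{(J+1)^2}
\]
of its squared norm in weight $J-2i$, for $0\le i\le J$. Since $\Theta$ has no part of odd weight, only
even $J$ occur in it. Looking at weight $0$ gives $h_j\le(j+1)^2g_j^2$. Looking at weight $J$ with $j=n$
gives $w_J\le(J+1)^2g_{n+J}g_{n-J}$. This proves \eqref{eq:wy}.

\emph{The function $G$.} Extend $G$ to real arguments using the gamma function. For $n/2\le j\le2n$,
Stirling's formula gives $G''(j)=g(j)+O(n^{-2})$, where in the two cases
\begin{align*}
g(j)&=\frac1{s+j}+\frac1{n+j}-\frac1j-\frac1{m+j}
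=\frac{j^2(m-s-n)-2nsj-nsm}{j(s+j)(n+j)(m+j)},\\
g(j)&=\frac1{s+j}-\frac1{2(m+j)}-\frac1{2j}=\frac{j(m-2s)-sm}{2j(s+j)(m+j)}.
\end{align*}
Since $S$ is typical, $nm\le s(m+2n)$. So the first numerator is at most
$(j-n)s\bigl(2j+m(j+n)/n\bigr)$, and the second is at most $(j-n)sm/n$. In both cases
\[
G''(j)\le(j-n)v(j)+O(n^{-2}),\qquad c_1\le n^2v(j)\le C_1,
\]
for constants $c_1,C_1>0$. Fix an integer $L\ge2$ with $c_1L^2\ge2C_1$. For $0\le x\le n/(2L)$, Taylor's
formula gives
\begin{equation}\label{eq:G}
LG(n+x)+G(n-Lx)-(L+1)G(n)\le\frac{(C_1L-c_1L^3)x^3}{6n^2}+C\le C-\frac{cx^3}{n^2}.
\end{equation}

\emph{The fractional moment.} Given $J$, let $x$ be the largest even integer with $Lx\le J/2$, and put
$\theta=y_{n+Lx}y_{n-Lx}/y_n^2$. Log-concavity gives
\[
y_{n+J}y_{n-J}\le y_n^2\theta,\qquad\theta\le1,\qquad y_{n+Lx}/y_n\le(y_{n+x}/y_n)^L .
\]
Therefore
\[
(y_{n+J}y_{n-J})^{1/2}\le y_n\theta^{1/(L+1)}\le y_{n+x}^{L/(L+1)}\,y_{n-Lx}^{1/(L+1)} .
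\]
H\"older's inequality, \eqref{eq:wy} and \eqref{eq:G} now give
$\E w_J^{1/2}\le n^Ce^{G(n)}e^{-\kappa J^3/n^2}$. We substitute this into \eqref{eq:cond}.
\end{proof}

\section{Implementation Details}

\subsection{Evaluating the truncation}

\begin{lemma}\label{lem:eval}
For typical $S$, the number $\Phi_r$ can be computed exactly in time
$\bigl(m\,2^r\binom{n+r}r\bigr)^{C}$.
\end{lemma}

\begin{proof}
Let $E_t$ be the diagonal operator on $\cH_n^s$ with entries $\prod_i\binom{a_i}{t_i}$. By
\eqref{eq:gamma}, the $E_t$ with $|t|=r$ are multiples of $\gamma_r^*(\proj t)$. So they form a basis of
the diagonal operators in $\cV_0\oplus\dots\oplus\cV_r$, and there are at most $\binom{n+r}r$ of them.
Each of the numbers $\Tr(E_tE_{t'})$ and $\Tr(E_t\tau)$ is the coefficient of $\xi^n$ in a product of $s$
explicit series. Solving a linear system, we obtain the expansion of $\tau_{\le r}$ in this basis. The
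same applies to $\tau'_{\le r}$.

It remains to evaluate $\Phi$ on the basis. For $X=\operatorname{diag}(x)$, summing over all $t$ gives
$\sum_tx^tE_t=\Gamma(I+X)$. In case (F), with $Y=\operatorname{diag}(y)$, we get
\[
\Phi(E_t,E_{t'})=D(m,n)\,[\xi^nx^ty^{t'}]\det\bigl(I-\xi(I+X)A(I+Y)A^*\bigr)^{-1}.
\]
In case (G), we apply \eqref{eq:takagi} to $(I+X)^{1/2}A$ and get
\[
\Phi(E_t,\rho)=\frac{D(m,n)\,(n/2)!}{(m/2)_{n/2}}\,[\xi^{n/2}x^t]
\det\bigl(I-\xi(I+X)B(I+X)B^*\bigr)^{-1/2}.
\]
These coefficients follow from $\det(I-\xi M)^{-\alpha}=\exp\bigl(\alpha\sum_j\xi^j\Tr M^j/j\bigr)$. We work
modulo the monomials which do not divide $\xi^nx^ty^{t'}$, in an algebra of dimension at most
$(n+1)4^r$.
\end{proof}

Since $\|\tau_{\le r}\|,\|\tau'_{\le r}\|\le1$, changing $U$ by $\eta\le1/n$ in operator norm changes
$\Phi_r$ by at most $CnD(m,n)\eta$. So it is enough to know $U$ to $O(n\log m+\log(1/\eps))$ bits.

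\subsection{From estimates to samples}\label{sec:sampling}

\begin{lemma}\label{lem:sample}
Let $0<\delta<1/2$. Suppose that a real, possibly randomized, estimator $\widetilde F_\sigma$ satisfies
$\sum_\sigma\pi(\sigma)\E|\widetilde F_\sigma-F_\sigma|\le\delta$. Then the readout can be sampled with
mean error at most $5\delta$ using $(n/\delta)^C$ calls to the estimator.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bessel}, we can choose $H=Cn^2/\delta$ so that
$\sum_\sigma\pi(\sigma)\E F_\sigma^2\le\delta H$. The sampler repeats the following steps at most
$\lceil2H\log(1/\delta)\rceil$ times, and returns a fixed outcome if nothing is accepted.
\begin{enumerate}
\item Draw $a\in\Omega$ uniformly by stars and bars, and let $\sigma$ be its class.
\item Compute $\widetilde F_\sigma$ with fresh randomness and clip it to $[0,H]$.
\item Accept $\sigma$ with probability equal to the clipped value divided by $H$.
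\end{enumerate}
Let $\widehat F_\sigma$ be the mean of the clipped value for fixed $U$, and let
$\eta(U)=\sum_\sigma\pi(\sigma)|\widehat F_\sigma-F_\sigma|$. Since $(F_\sigma-H)_+\le F_\sigma^2/H$, we have
$\E\eta\le2\delta$.

If $\eta\le1/2$, then each round accepts with probability at least $1/(2H)$, so all rounds fail with
probability at most $\delta$. The accepted outcome has law proportional to $\pi\widehat F$, which is within
total variation distance $\eta$ of $\pi F$. If $\eta>1/2$, the error is trivially at most $2\eta$. Hence the
mean error is at most $\delta+2\E\eta\le5\delta$.
\end{proof}

\subsection{Assembling the algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta=\eps/5$, and let $C'$ be the exponent of $m$ in Theorem \ref{thm:trunc}. For a suitable choice
of the constants in \eqref{eq:range}, the first term of the bound in Theorem \ref{thm:trunc} is at most
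$\delta/2$. So is the second term for $r=\lfloor c_0n\rfloor$, because it is then at most
$m^{C'}e^{-r/12}$ and $n\ge n^2/(Km)$.

Let $r\ge1$ be the least order for which the second term is at most $\delta/2$. If $r>1$, then minimality
gives
\[
e^{r-1}\le\Bigl(\frac n{C_0(r-1)}\Bigr)^{r-1}\le\bigl(2m^{C'}/\delta\bigr)^{12}.
\]
It follows that $2^r$ and $\binom{n+r}r\le(n+1)\bigl(\frac{2en}{r-1}\bigr)^{r-1}$ are at most $(m/\eps)^C$.
By Lemma \ref{lem:eval}, we can compute $\widetilde P_U(S)=\pi(S)\widetilde F_S$ in the stated time. This
proves the first claim, and Lemma \ref{lem:sample} gives the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In the second case, \eqref{eq:range} holds when $C_A$ is large enough. In the first case, either
\eqref{eq:range} holds or $2^m\le(m/\eps)^C$, and then we can compute every $p_U(a)$ by Ryser's formula.

In the third case, let $\nu>0$ be the mean number of photons per mode. The total number $n$ satisfies
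$\E\,\xi^{n/2}=(1-\nu(\xi-1))^{-m/2}$. By the Chernoff bound, $\nu m/2\le n\le2\nu m$ except with
probability $2e^{-cm}$, where the constants now depend on $\nu$. If $\eps\ge m^Ce^{-cm}$, we sample $n$
and apply Theorem \ref{thm:main} to the input (G). Otherwise $2^m\le(m/\eps)^C$, and we compute all click
probabilities by the Torontonian formula of \cite{QAK}, in time $2^{O(m)}$.
\end{proof}

\appendix
\section{Analysis for General Detectors}

In this appendix we prove Theorem \ref{thm:other}. Here all degrees refer to $\mathrm U(m)$, and $\sigma$
runs over the classes defined by $\varphi$. Let $\delta=\eps/5$ and $r=\lceil C_2\log(n/\delta)\rceil$ for
a large constant $C_2$. Since $\eps\ge e^{-n^{1/4}}$, we have $r^3\le n$ for large $n$. By Lemma
\ref{lem:sample}, it suffices to estimate $F_\sigma$ with mean error $\delta$.

\subsection{Discarding the degrees above $r$}

By Lemmas \ref{lem:input} and \ref{lem:bessel}, the degrees $r<d<n-r$ contribute at most
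$3ne^{-r/(2K+4)}\le\delta^2/8$ to $\sum_\sigma\pi(\sigma)\E F_\sigma^2$.

For the remaining degrees, let $\theta|\Omega|$ be the number of classes, so that $\theta$ is the mean of
$1/|\sigma(a)|$ for uniform $a\in\Omega$. Let $n_j$ be the number of entries of $a$ equal to $j$. Rearranging
the entries equal to $u$ or $v$ shows that $|\sigma(a)|\ge2^{\min(n_u,n_v)}$.

A uniform $a$ is a vector of independent geometric variables with ratio $x=n/(m+n)\le1/2$, conditioned
on $|a|=n$. Such a variable takes each of the values $u,v$ with probability at least $x^v/2$. By
\eqref{eq:mode}, the conditioning costs a factor of at most $Cn$. Hence
\[
\theta\le\E2^{-n_u}+\E2^{-n_v}\le Cn\,e^{-\Lambda/4}.
\]
For $d\ge n-r$, we have $R_d\le\theta|\Omega|$ and $N(m,d)\ge\frac13(2K+1)^{-r}|\Omega|$. By Lemma
\ref{lem:bessel}, these degrees contribute at most $9(r+1)(2K+1)^r\theta$. This is at most $\delta^2/8$ for a
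suitable choice of the constants in Theorem \ref{thm:other}. So $\sum_{d\le r}F_\sigma^{(d)}$ approximates
$F_\sigma$ with mean error at most $\delta/2$.

\subsection{Estimating the degrees up to $r$}

Unbiased estimators for the low degrees are obtained in \cite{GJ,Lim,AM} by color coding. We give a short
construction using random diagonal matrices.

For an integer $1\le k\le n$, let $z=3k\zeta$, where $\zeta$ is a $(2n+1)$-th root of unity chosen with
probability proportional to
\[
1+2\operatorname{Re}\sum_{j=1}^k\binom kj(3k\zeta)^{-j}.
\]
This is positive because $e^{1/3}-1<1/2$, and $\E z^j=\binom kj$ for $0\le j\le n$. For $k=0$ let $z=0$.
Given $a$, let $Z_a$ be the diagonal matrix with independent entries of this form, with $k=a_i$. By
\eqref{eq:gamma},
\[
\E\,\Gamma_d(Z_a)=\binom nd\gamma_d(\proj a).
\]
Given $\sigma$, we draw $a\in\sigma$ uniformly, by dynamic programming over the partial sums of $a$. We then
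draw $Z=Z_a$ and an independent $Z'=Z_{(1,\dots,1,0,\dots,0)}$. By the bilinear form of \eqref{eq:trace},
\[
T_d=\frac{(m+d)_d}{(m+n)_d}\,D(m,d)\binom nd^{-1}\Tr\bigl(\Gamma_d(Z)_d\,\Gamma_d(UZ'U^*)_d\bigr)
\]
is an unbiased estimator of $F_\sigma^{(d)}$.

\subsubsection{The variance}
Schur orthogonality gives
\[
\E_U|T_d|^2\le9\binom nd^{-2}\|\Gamma_d(Z)\|^2\|\Gamma_d(Z')\|^2,
\qquad
\|\Gamma_d(Z_a)\|^2=9^d\sum_{|t|=d}\prod_ia_i^{2t_i}.
\]
In particular, $\|\Gamma_d(Z')\|^2\le(18n)^d/d!$. If $\sigma$ has law $\pi$, then $a$ is uniform on $\Omega$,
and $\E\prod_i\binom{a_i}{k_i}=[n]_{|k|}/(m)_{|k|}\le1$. The power $a_i^j$ is a sum of at most $2^jj!$
binomial coefficients $\binom{a_i}k$, one for each ordered partition of a $j$-set. Therefore
\[
\E\prod_ia_i^{2t_i}\le4^d\prod_i(2t_i)!\le16^d\prod_it_i!^2\le16^dd^{2(d-o)},
\]
where $o$ is the number of nonzero entries of $t$. There are at most
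$2^d\binom mo\le2^d\frac{m^d}{d!}(d/m)^{d-o}$ such $t$. As $d^3\le m$, we obtain
$\E\|\Gamma_d(Z)\|^2\le(Cn)^d/d!$, and hence $\E|T_d|^2\le C^d$. Averaging $(n/\delta)^C$ independent copies of
$\operatorname{Re}\sum_{d\le r}T_d$ therefore adds a mean error of at most $\delta/2$.

\subsubsection{The running time}
Put $Z''=UZ'U^*$. The Husimi function of $\Gamma_d(Z)$ is $(\alpha^*Z\alpha)^d$, and the projection onto the
harmonics of bidegree $(d,d)$ has kernel $(\dim\cV_d)Z_d(|\langle\alpha,\alpha'\rangle|^2)$. By
\eqref{eq:zonal} and \eqref{eq:berezin}, the trace in $T_d$ is thus an explicit linear combination of the
integrals
\[
\iint(\alpha^*Z\alpha)^d(\alpha'^*Z''\alpha')^d\,|\langle\alpha,\alpha'\rangle|^{2j}\,d\alpha\,d\alpha',
\qquad0\le j\le d,
\]
over two unit spheres. Passing to standard complex Gaussian vectors, the $j$-th integral equals
\[
\left(\frac{d!\,j!}{(m)_{d+j}}\right)^2[x^dy^dw^{2j}]
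\det\begin{pmatrix}I-xZ&-wI\\-wI&I-yZ''\end{pmatrix}^{-1}.
\]
This is a coefficient of a power series in three variables and can be computed in polynomial time. Lemma
\ref{lem:sample} now completes the proof of Theorem \ref{thm:other}.\qed

\end{document}
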